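# Trees of manifolds of every dimension as limit sets of convex cocompact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the connected boundary of a compact oriented PL manifold that embeds in $\mathbb R^{d-1}$. We show that the tree of manifolds $\mathcal X(M)$ is the limit set of a convex cocompact subgroup of $\mathrm{Isom}(\mathbb H^d)$. In particular, for every $n\ge3$, infinitely many non-standard Čech cohomology $n$-spheres are limit sets in $\partial_\infty\mathbb H^{n+2}$, and this ambient dimension is optimal. We also give a two-generated convex cocompact reflection group of $\mathbb H^4$ whose limit set is the Pontryagin sphere.

## 1. Introduction

Let $M$ be a closed connected $n$-manifold, oriented if it is orientable. Jakobsche's *tree of manifolds* $\mathcal X(M)$ is an inverse limit of increasingly dense connected sums of copies of $M$ (see [J] and §2). The Pontryagin sphere is $\mathcal X(T^2)$.

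### Previously known results

- Douba, Lee, Marquis and Ruffoni [DLMR1] realized $\mathcal X(T^2)$ as the limit set of two convex cocompact groups. One is generated by 50 reflections of $\mathbb H^4$, the other by two isometries of $\mathbb H^6$.
- In [DLMR2] they treated closed manifolds $N$ of dimension at most 3. They realized $\mathcal X(N\#\overline N)$, or $\mathcal X(N)$ for non-orientable $N$, in $\partial_\infty\mathbb H^v$, where $v$ is the number of vertices of a triangulation of $N$. The Poincaré sphere gives a non-standard Čech cohomology 3-sphere in $\partial_\infty\mathbb H^{16}$, answering a question of Kapovich. They noted that this space embeds in $\mathbb S^4$ and asked whether the ambient dimension can be lowered accordingly.
- Ma, Yoon and Zheng [MYZ], extending work of Ma and Zheng, realized the Pontryagin surfaces $\Pi_p$, $2\le p\le8$, in $\partial_\infty\mathbb H^5$. These include $\Pi_2=\mathcal X(\mathbb{RP}^2)$.
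- Świątkowski [Sw1, Theorem 1] showed that $\mathcal X(M)$ is the boundary of an *abstract* hyperbolic group if the PL manifold $M$ is non-orientable or bounds an oriented PL manifold.

To my knowledge, no tree of manifolds of dimension at least 4, other than a sphere, was known to be the limit set of a convex cocompact group in a real hyperbolic space.

### New results

**Theorem A.** *Let $n\ge2$, and let $W$ be a compact PL $(n+1)$-manifold with nonempty connected boundary $M$. Assume that $W$ is oriented or that $M$ is non-orientable. If $W$ embeds piecewise linearly in $\mathbb R^{d-1}$, then every cocompact arithmetic lattice of simplest type in $\mathrm{Isom}(\mathbb H^d)$ has a torsion-free convex cocompact subgroup with limit set homeomorphic to $\mathcal X(M)$.*

Such lattices exist in every dimension.

**Corollary B.** *The following spaces are limit sets of convex cocompact groups acting on the indicated hyperbolic spaces.*

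1. *On $\mathbb H^{n+2}$, for every $n\ge2$: the space $\mathcal X(M)$ for every smooth closed connected hypersurface $M\subset\mathbb R^{n+1}$, for example $\mathcal X(T^n)$.*
2. *On $\mathbb H^{n+2}$, for every $n\ge3$: infinitely many pairwise non-homeomorphic Čech cohomology $n$-spheres, none of them a sphere. In particular, the example of [DLMR2] for $\mathbb H^{16}$ occurs already for $\mathbb H^5$.*
3. *On $\mathbb H^6$: the space $\mathcal X(M)$ for every closed connected oriented 3-manifold $M$.*
4. *On $\mathbb H^{2n+4}$, for every $n\ge2$: every tree of $n$-manifolds in Świątkowski's theorem above.*

*In (1) and (2), the dimension $n+2$ is the least possible whenever the space is not a sphere.*

The groups in Theorem A are not reflection groups. For the Pontryagin sphere, a separate short argument gives one reflection group with the optimal features of both examples of [DLMR1], although it is not right-angled.

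**Theorem C.** *For $q\ge7$, the Coxeter group $\Gamma_q$ with linear diagram $[q,3,3,q]$ is a convex cocompact reflection group of $\mathbb H^4$ whose limit set is the Pontryagin sphere. For odd $q$ it is generated by two elements. The dimension 4, the number of generating reflections 5, and the number of generators 2 are all minimal.*

### Method

We build a piecewise geodesic pseudomanifold inside a closed arithmetic manifold, with one singular point whose link is $M$. Cutting pieces out of arithmetic manifolds along hyperplanes goes back to Charney and Davis [CD]. We use arbitrary angles, and control the pieces with the connected intersection theorem of Haglund and Wise.

Computing a boundary as an inverse limit of connected sums of links is an idea of Davis and Januszkiewicz [DJ], developed in [Sw1]. Those arguments need a CAT(0) metric, and our induced metric need not be one. Proposition 2 below replaces them.

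## 2. Trees of manifolds

We recall [Sw1, Definition 1.1]. Let $\mathcal M$ be a finite family of closed connected $n$-manifolds, either all oriented or with at least one non-orientable member. Consider an inverse sequence $f_k:X_{k+1}\to X_k$ of closed connected $n$-manifolds, with $X_1$ homeomorphic to a member of $\mathcal M$. It is a *weak Jakobsche sequence* if each $X_k$ contains a finite family $\mathcal D_k$ of disjoint collared $n$-discs, labelled by members of $\mathcal M$, such that:

- **(J1)** $f_k$ is a homeomorphism over the complement of the interiors of these discs. The preimage of a disc labelled $N$ is a *punctured* $N$, that is, $N$ minus the interior of a collared disc.
- **(J2)** For $l>k$, the projections to $X_k$ of the discs of $\mathcal D_l$ miss the boundaries of the discs of $\mathcal D_k$.
- **(J3)** For each $k$, the projections to $X_k$ of the discs of $\bigcup_{l\ge k}\mathcal D_l$ have diameters tending to 0, and those with any given label have dense union.

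In the oriented case the $X_k$ are oriented, and the identifications with members of $\mathcal M$ must preserve orientation.

The inverse limit depends only on $\mathcal M$ and is denoted $\mathcal X(\mathcal M)$. Moreover,
$$\mathcal X(\{M_1,\dots,M_l\})\cong\mathcal X(M_1\#\cdots\#M_l).\tag{1}$$
See [Sw1, Theorem 1.3 and the remarks after Definition 1.4]; the proofs are in [Sw2].

**Lemma 1.** *Let $f_k:X_{k+1}\to X_k$ be maps of closed connected $n$-manifolds, with $X_1\cong M$. Suppose each $X_k$ has a finite set of "pinch points" such that:*

- *$f_k$ is a homeomorphism over the complement of this set;*
- *each pinch point $q$ is the centre of a coordinate disc in which every smaller concentric disc has as preimage a punctured $L_q$, where $L_q\in\{M,\mathbb S^n\}$;*
- *for each $k$, the pinch points with $L_q=M$ in the spaces $X_l$, $l\ge k$, project to a dense subset of $X_k$.*

*In the oriented case, assume the identifications preserve orientation. Then $\varprojlim X_k\cong\mathcal X(M)$.*

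*Proof.* We follow [Sw1, §3]. Add to each $X_k$ finitely many dummy pinch points, labelled $\mathbb S^n$, whose projections are $1/k$-dense in $X_1,\dots,X_k$. By induction on $k$, choose disjoint concentric discs about the pinch points of $X_k$ with two properties:

- their boundaries miss the countably many projections of later pinch points;
- their projections to $X_1,\dots,X_k$ have diameter less than $1/k$ and miss the boundaries of the discs chosen at earlier stages.

The first property excludes only countably many radii. The second holds for small radii, by the first property at earlier stages. We get a weak Jakobsche sequence for $\{M,\mathbb S^n\}$, and (1) applies. ∎

## 3. Sparse arrangements

Balls are closed, and $\lambda B$ is the ball concentric with $B$ with $\lambda$ times its radius.

Let $\mathcal H$ be a locally finite set of hyperplanes of $\mathbb H^d$. A *flat* is a nonempty intersection of members of $\mathcal H$; the empty subfamily gives the flat $\mathbb H^d$. Two points lie in the same *open cell* if, for each hyperplane, they both lie on it or both lie strictly on the same side of it. A *cell* is the closure of an open cell, and a *subcomplex* is a union of cells. PL notions refer to the Klein model. Links depend only on tangent cones, so isometries preserve their PL types.

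Call $\mathcal H$ **$(m,c,R)$-sparse** if, for every $p\in\mathbb H^d$ and $r\le R$, at most $m$ hyperplanes meet $B(p,r)$, and these have a common point in $B(p,r+c)$.

An **$M$-complex** is a connected subcomplex $Y$ with a nonempty subset $\mathcal S\subset Y$ such that:

- each point of $\mathcal S$ is a flat, and $Y$ lies in a bounded neighbourhood of $\mathcal S$;
- the link of $Y$ is PL homeomorphic to $M$ at points of $\mathcal S$, and to $\mathbb S^n$ at all other points;
- if $M$ is oriented, then the manifold $Y\setminus\mathcal S$ is oriented, and the links at points of $\mathcal S$ are copies of $M$ as oriented manifolds.

**Proposition 2.** *Given $d,m,c$, there is $R$ such that every $M$-complex $Y$ in an $(m,c,R)$-sparse arrangement in $\mathbb H^d$ is quasiconvex, and its accumulation set $\partial_\infty Y\subset\partial_\infty\mathbb H^d$ is homeomorphic to $\mathcal X(M)$.*

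We prove this in §5, after deducing Theorem A from it.

## 4. Proof of Theorem A

### A Helly property

We use three known results.

**(a)** A cocompact arithmetic lattice of simplest type has a finite-index subgroup that is the fundamental group of a compact nonpositively curved special cube complex [HW]; see also [BHW].

**(b)** Let a hyperbolic group act geometrically on a CAT(0) cube complex. Every quasiconvex subgroup acts cocompactly on a convex subcomplex, which can be chosen to contain any given compact set [Ha, SW].

**(c)** Given finitely many based local isometries $C_i\to C$ of compact connected special cube complexes, there is a finite based cover of $C$ in which the based elevations of the $C_i$ are embedded and every intersection of them is connected ([HW, Theorem 4.25]; in this form, [Sh, Theorem 1.8]).

**Lemma 3.** *Let $G<\mathrm{Isom}(\mathbb H^d)$ be a cocompact lattice that is the fundamental group of a compact special cube complex $C$. Let $P_1,\dots,P_l$ be nonempty closed convex sets whose stabilizers in $G$ act cocompactly on them. Then $G$ has a finite-index subgroup $G'$ with the following property. Whenever translates $\gamma_\alpha P_{i_\alpha}$, with $\gamma_\alpha\in G'$, have a common point, there is a single $g\in G'$ with $\gamma_\alpha P_{i_\alpha}=gP_{i_\alpha}$ for all $\alpha$.*

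*Proof.* Fix $o\in\mathbb H^d$, a number $D$ such that $Go$ is $D$-dense, and a vertex $x_0$ of the universal cover $\widetilde C$. The stabilizer $G_i$ of $P_i$ is quasiconvex, and
$$A_i=\{h\in G:\operatorname{dist}(ho,P_i)\le D\}$$
is a finite union of cosets $G_ih$. By (b), there is a convex $G_i$-cocompact subcomplex $\widetilde C_i$ containing $x_0$ and $A_ix_0$.

Apply (c) to the maps $\widetilde C_i/G_i\to C$. This gives a cover $\widetilde C/G'$ with based elevations $C_i'=\widetilde C_i/(G_i\cap G')$. Since these are embedded,
$$\gamma\in G',\quad\gamma\widetilde C_i\cap\widetilde C_i\ne\emptyset\quad\Longrightarrow\quad\gamma\in G_i.\tag{2}$$

Let $p\in\bigcap\gamma_\alpha P_{i_\alpha}$, and choose $h\in G$ with $\operatorname{dist}(ho,p)\le D$. Then $hx_0\in\bigcap\gamma_\alpha\widetilde C_{i_\alpha}$. Join the image of $hx_0$ to the base point by a path in the connected set $\bigcap C'_{i_\alpha}$. Its lift starting at $hx_0$ ends at some $gx_0$ with $g\in G'$. By (2), the lift stays in every $\gamma_\alpha\widetilde C_{i_\alpha}$. Thus $g\widetilde C_{i_\alpha}$ meets $\gamma_\alpha\widetilde C_{i_\alpha}$, and (2) gives $g^{-1}\gamma_\alpha\in G_{i_\alpha}$. ∎

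We will also use a standard fact. If a locally finite family of closed sets is invariant under a cocompact lattice, then the stabilizer of each member acts cocompactly on it.

### The arrangement

Up to conjugacy, the given lattice is commensurable with the integral orthogonal group of a form
$$a_1x_1^2+\dots+a_dx_d^2-a_0x_0^2,\qquad a_i>0,$$
defined over a totally real number field, all of whose other Galois conjugates are definite. By (a), pass to a torsion-free, orientation-preserving, finite-index subgroup $G_0$ that is the fundamental group of a compact special cube complex.

The Klein model in the chart $x_0=1$ is an ellipsoid in $\mathbb R^d$ centred at $o=0$. A linear hyperplane with rational coefficients has a locally finite $G_0$-orbit. Indeed, the orbit of a normal vector has bounded denominators and bounded nontrivial Galois conjugates, so it is discrete. Hence the stabilizer of such a hyperplane acts cocompactly on it.

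Embed $W$ as a finite simplicial complex in $\{x_d=1\}\subset\mathbb R^d$, and perturb its vertices to be rational. Let $CW$ be the infinite cone on $W$ with apex $0$. Choose distinct rational linear hyperplanes $H_1,\dots,H_m$ with intersection $\{0\}$, such that the cone on each simplex is an intersection of closed half-spaces bounded by them.

For $I\subset\{1,\dots,m\}$ nonempty, $\sinh\operatorname{dist}(p,\bigcap_IH_i)$ is the norm of the projection of $p$, in the hyperboloid model, to the span of the normals of these hyperplanes. Equivalence of norms therefore gives $c\ge0$ such that
$$\sinh\operatorname{dist}\Big(p,\bigcap_{i\in I}H_i\Big)\le e^c\max_{i\in I}\sinh\operatorname{dist}(p,H_i)\tag{3}$$
for all $p$ and $I$. Let $R=R(d,m,c)$ be given by Proposition 2.

Apply Lemma 3 to the closed $R$-neighbourhoods of the $H_i$, obtaining $G_1<G_0$. Put
$$\mathcal H=G_1\{H_1,\dots,H_m\}.$$
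The hyperplanes of $\mathcal H$ meeting any given $R$-ball form a translate of a subfamily of $\{H_1,\dots,H_m\}$. By (3) and the inequality $e^c\sinh r\le\sinh(r+c)$, the arrangement $\mathcal H$ is $(m,c,R)$-sparse. In particular, its hyperplanes through $o$ are exactly the $H_i$.

### The complex

Let $\Omega$ be the intersection of the closed half-spaces that contain $o$ and are bounded by hyperplanes of $\mathcal H$ missing $o$. It is the union of the finitely many cells $\sigma_1,\dots,\sigma_l$ containing $o$. The set
$$U_0=\Omega\cap CW$$
is the union of some of these cells.

Near any point of $\mathbb H^d$, the set $\Omega$ agrees with a compact convex polytope $\Omega'\subset\mathbb R^d$ having $0$ in its interior. The set $\Omega'\cap CW$ is the cone on $\partial\Omega'\cap CW$. The latter is a link of $0$ in $CW$, hence is PL homeomorphic to $W$. So $U_0\setminus\{o\}$ is a PL $(n+2)$-manifold with boundary, and it is oriented if $W$ is.

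Apply Lemma 3 again, now to $G_1$ and the cells $\sigma_i$, obtaining $G_2<G_1$. Put $U=G_2U_0$. For each $p\in U$, there is $g\in G_2$ such that every cell $\gamma\sigma_i$ containing $p$, with $\gamma\in G_2$, equals $g\sigma_i$. Hence
$$U=gU_0\quad\text{in a neighbourhood of }p.\tag{4}$$
For $p=o$ we have $g=1$, since $\{o\}$ is one of the cells and $G_2$ is torsion-free.

Thus $U\setminus G_2o$ is a PL $(n+2)$-manifold with boundary. Let $\widehat Y$ be the union of its boundary with $G_2o$. This is a subcomplex, namely the union of the $(n+1)$-cells lying in exactly one $(n+2)$-cell of $U$. Its link is $M$ at points of $G_2o$ and is a PL $n$-sphere elsewhere.

Suppose $W$ is oriented, and suppose $\gamma\sigma_i=\sigma_j$ with $\gamma\in G_2$. Lemma 3 gives $i=j$. It also gives $\gamma\sigma=\sigma$ for every cell $\sigma\supset\sigma_i$, since $\gamma\sigma$ meets $\sigma$. So $\gamma$ preserves a chain of cells from $\sigma_i$ to a $d$-cell, each a facet of the next. As $\gamma$ preserves the orientation of $\mathbb H^d$, it preserves that of $\sigma_i$.

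The orientations of the top cells of $U_0$ therefore extend $G_2$-equivariantly to all top cells of $U$. The identifications (4) respect them. Hence $U\setminus G_2o$ and its boundary have $G_2$-invariant orientations. Choose the sign so that the oriented link of $\widehat Y$ at $o$ is $M$.

Finally, let $Y$ be the component of $\widehat Y$ containing $o$, and let $\Gamma$ be its stabilizer in $G_2$. Then $\Gamma$ acts cocompactly on $Y$, so $Y$ is an $M$-complex with $\mathcal S=Y\cap G_2o=\Gamma o$. By Proposition 2, the orbit $\Gamma o$ is quasiconvex. Thus $\Gamma$ is convex cocompact, with limit set $\partial_\infty Y\cong\mathcal X(M)$. ∎

## 5. Proof of Proposition 2

We construct an almost radial flow that preserves $Y$ outside a family of widely separated balls. Crossing a ball changes the cross-section of $Y$ by a connected sum with a link.

Let $s$ be large in terms of $d$ and $c$; finitely many lower bounds on $s$ appear below. Put
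$$R=1000^{\,m+2^m+1}s.$$
Fix $o\in\mathcal S$. Write $\rho=\operatorname{dist}(o,\cdot)$ and $S_t=\rho^{-1}(t)$, and let $N_z$ be the gradient of $\operatorname{dist}(z,\cdot)$. We use two elementary facts.

**(Cone)** Suppose a point $a$ of a ball $B$ lies on every hyperplane meeting $B$. Then each segment $(a,x]$ with $x\in B$ lies in one open cell. So $Y\cap B$ is empty or is a cone with apex $a$.

**(Angle)** A segment at distance $h$ from $x$ subtends at $x$ an angle $\alpha$ with $\sin(\alpha/2)\le1/\cosh h$. This follows from the formula for the angle of parallelism.

### Step 1. Good balls

For a flat $F$, let $z(F)$ be its point nearest to $o$. Let $\mathcal C$ be the set of all these points. A ball of radius at most $R$ meets at most $2^m$ flats, so it contains at most $2^m$ points of $\mathcal C$.

Call $B=B(a,r)$ *good* if $s\le r\le R$, every hyperplane meeting $100B$ contains $a$, and $\mathcal C\cap100B\subset\frac12B$.

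*Every point $p$ lies in $\frac12B$ for some good ball $B$.* For $u\le R$, the number of hyperplanes meeting $B(p,u)$ plus the number of points of $\mathcal C$ in $B(p,u)$ is at most $m+2^m$. So this number is the same for $u$ and $1000u$, for some $u=1000^ks\le R/1000$. The hyperplanes concerned have a common point $a\in B(p,u+c)\subset B(p,2u)$. The ball $B(a,6u)$ is then as required.

Consider the nonempty sets $\mathcal C\cap B$ with $B$ good. Their cardinalities are bounded. For each such set that is maximal under inclusion, choose one good ball $B_j=B(a_j,r_j)$ defining it. Then
$$\mathcal C\subset\bigcup_j\tfrac12B_j,\qquad\text{and the balls }10B_j\text{ are pairwise disjoint.}\tag{5}$$
Indeed, if $10B_i$ meets $10B_j$ and $r_i\le r_j$, then $B_i\subset21B_j$. Hence $\mathcal C\cap B_i\subset\mathcal C\cap B_j$, and $i=j$ by maximality.

A point of $\mathcal S$ is a flat, so it belongs to $\mathcal C$ and lies in some $B_j$. All hyperplanes through it contain $a_j$, so it equals $a_j$. Number the balls so that $a_0=o$. Let
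$$J=\{j\ne0:a_j\in Y\}.$$
By (Cone), $Y$ misses $100B_j$ when $a_j\notin Y$. When $a_j\in Y$, the set $L_j=Y\cap\partial B_j$ is a copy of the link of $a_j$. It is $M$ if $a_j\in\mathcal S$ and $\mathbb S^n$ otherwise.

### Step 2. Quasiconvexity

Let $x,y\in Y$ be at distance at most $s$. By Step 1 and (Cone), there is a point $a$ with $[a,x]\cup[a,y]\subset Y$. Hyperbolic triangles are 1-slim, so $[x,y]$ lies within distance 1 of $Y$.

Now join arbitrary $x,y\in Y$ by a chain $x_0,\dots,x_l$ in $Y$ with steps at most 3 and with $l$ minimal. If $|i-j|\le s/3$, divide $[x_i,x_j]$ into pieces of length at most 1 and move the division points into $Y$. Minimality gives
$$|i-j|-1\le\operatorname{dist}(x_i,x_j)\le3|i-j|.$$
For $s$ large, the local-to-global theorem for quasigeodesics and the Morse lemma [CDP, Chapter 3] show that $[x,y]$ lies within a universal distance $\kappa$ of the chain. So $Y$ is $\kappa$-quasiconvex. Put $b=\kappa+20$.

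### Step 3. The entrance to a ball

For $j\ne0$, let $e_j$ be the point $[o,a_j]\cap\partial B_j$. Let $F_j$ be the intersection of the hyperplanes meeting $B(e_j,b)$, and put $z_j=z(F_j)$. Then $a_j\in F_j$ by goodness, and $\operatorname{dist}(e_j,F_j)\le b+c$ by sparseness.

We claim that $z_j\notin100B_j$. Otherwise $z_j\in\frac12B_j$. The projection of $e_j$ to $F_j$ lies on $[z_j,a_j]$, so we would get $\operatorname{dist}(e_j,F_j)\ge s/2>b+c$, a contradiction.

Let $\ell_j\subset F_j$ be the line through $z_j$ and $a_j$, and let $e_j'$ be the point $[z_j,a_j]\cap\partial B_j$. The segment $[o,z_j]$ is at distance more than $100r_j$ from $a_j$. By (Angle),
$$\operatorname{dist}(e_j,e_j')\le\frac{\pi\sinh r_j}{\cosh(100r_j)}<1.$$

Suppose $j\in J$. By Step 2, $Y$ meets $B(e_j,b)$. All hyperplanes meeting this ball contain $\ell_j$. Therefore

$$\text{inside }B(e_j,b),\ Y\text{ is a union of closed half-planes bounded by }\ell_j,\text{ and }e_j'\in Y.\tag{6}$$

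Let $Q_j$ be the set of directions normal to $\ell_j$ of these half-planes. Its suspension is the link of $Y$ at $e_j'$, a PL $n$-sphere. So $Q_j$ is a PL $(n-1)$-sphere.

### Step 4. The flow

*There is a smooth vector field $V$ on $\{\rho\ge r_0\}$ such that:*

- **(V1)** $d\rho(V)=1$ and $|V-N_o|+|\nabla V-\nabla N_o|\le1/100$;
- **(V2)** outside $\bigcup_j\frac45B_j$, the field $V$ is tangent to every hyperplane of $\mathcal H$;
- **(V3)** on $B(e_j,10)$, for $j\ne0$, the field $V$ is a positive multiple of $N_{z_j}$.

Take a maximal 1-separated set $\{p_i\}$ in $\mathbb H^d$. Take a smooth partition of unity $\{\phi_i\}$, with $\phi_i$ supported in $B(p_i,2)$ and $\sum|\nabla\phi_i|$ bounded in terms of $d$. Define flats $E_i$ as follows.

1. If $p_i\in\frac34B_j$ for some $j$, let $E_i=\mathbb H^d$.
2. If $p_i\in B(e_j,b-2)$ for some $j\ne0$, let $E_i=F_j$.
3. Otherwise, let $E_i$ be the intersection of the hyperplanes meeting $B(p_i,2)$.

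These cases are exclusive when $s>4b$. Put
$$V'=\sum_i\phi_iN_{z(E_i)},\qquad V=V'/d\rho(V').$$

In case 1, $z(E_i)=o$. In cases 2 and 3, put $z=z(E_i)$ and let $x\in B(p_i,2)$. Then $\operatorname{dist}(x,E_i)\le2b+c+2$, and $\operatorname{dist}(x,z)\ge s/4-2$ by (5). Projection to $E_i$ is 1-Lipschitz and sends $[o,z]$ to $z$. Hence
$$\operatorname{dist}(x,[o,z])\ge s/4-2b-c-4.$$
By (Angle) and the formula
$$\nabla N_z=\coth(\operatorname{dist}(z,\cdot))\,(I-N_z\otimes N_z),$$
the field $N_z-N_o$ tends to 0 in $C^1$ on $B(p_i,2)$, uniformly as $s\to\infty$. Since $V'-N_o=\sum\phi_i(N_{z(E_i)}-N_o)$, property (V1) holds for large $s$.

In cases 2 and 3, every hyperplane meeting $B(p_i,2)$ contains $z(E_i)$, so $N_{z(E_i)}$ is tangent to it. This gives (V2). Only case 2 contributes on $B(e_j,10)$, which gives (V3).

The flow of $V$ has three properties.

**(F1)** *It has speed at most 2. Its time-$t$ map, for $t\ge0$, sends $S_u$ onto $S_{u+t}$ and expands tangent vectors of $S_u$ by at least $e^{t/2}$.* Indeed, (V1) gives $\langle\nabla_wV,w\rangle\ge\frac12|w|^2$ for $w\perp N_o$.

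**(F2)** *Each function $h=\cosh\operatorname{dist}(a,\cdot)$ is strictly convex along flow lines parametrized by arclength.* Indeed, flow lines have geodesic curvature less than 1 by (V1), while $\operatorname{Hess}h=hI$ and $|\nabla h|<h$.

**(F3)** *A flow segment avoiding the interiors of the balls $B_j$, $j\in J$, either lies in $Y$ or misses $Y$.* Indeed, by (V2) it stays locally in one open cell, except inside balls that miss $Y$.

Let $\theta:\{\rho\ge r_0\}\to\partial B_0$ be projection along flow lines. We use $(\theta,\rho)$ to identify $\{\rho\ge r_0\}$ with $\partial B_0\times[r_0,\infty)$.

### Step 5. Crossing a ball

Fix $j\in J$ and drop the index. Let $\partial^-B$ and $\partial^+B$ be the subsets of $\partial B$ where $\langle V,N_a\rangle\le0$ and $\langle V,N_a\rangle\ge0$, respectively. By (F2), a flow line meeting $B$ meets each of them exactly once. So $\theta$ maps each of them homeomorphically onto $O=\theta(B)$.

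Suppose $w\notin B$, $x\in\partial B$ and $\angle_x(w,a)\ge\pi/3$. By (Angle), $x$ is within $3/2$ of $[w,a]$, hence within 3 of the point $[w,a]\cap\partial B$. With $w=o$ and (V1), this gives $\partial^-B\subset B(e,3)$. With $w=z$, it shows that the round cap of $\partial B$ visible from $z$ lies in $B(e,4)$. By (V3), **$\partial^-B$ is exactly this cap**, which is centred at $e'$.

By (6), $Y$ meets this cap, and each slightly larger concentric cap, in a cone on $Q$. Therefore
$$Y\cap\partial^-B\text{ is a collared }n\text{-disc in }L,\qquad Y\cap\partial^+B\text{ is a punctured }L.\tag{7}$$

Next we define a collapsing map. Put $\delta=\operatorname{dist}(z,a)$, and consider the sphere centred at $z$ through $e'$. The rays from $z$ that meet $B$ cut out a round disc on this sphere, with centre $e'$ and intrinsic radius
$$\lambda=\sinh(\delta-r)\arcsin\frac{\sinh r}{\sinh\delta}\le\frac\pi4.$$
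Let $D$ be the concentric disc of radius $2\lambda$. Then $D\subset B(e,3)$, and by (V3), $\theta$ maps the inner disc of radius $\lambda$ onto $O$. By (6), $Y\cap D$ is a radial cone on $Q$.

Put $\tau=\rho(e)$. Flowing for times of absolute value at most 3 carries $D$ to a disc $\Delta\subset S_\tau$. This motion stays in $B(e,9)$, so it follows rays from $z$ and preserves $Y$. The resulting diffeomorphism $D\to\Delta$ and its inverse have universally bounded derivatives, because $V$ is normal to $D$ and $|\nabla V|\le2$.

In polar coordinates on $D$, consider the 2-Lipschitz map
$$(u,\omega)\longmapsto(\max\{0,2u-2\lambda\},\omega).$$
Transfer it to $\Delta$ and extend by the identity. We obtain a map $\pi:S_\tau\to S_\tau$ that is $K$-Lipschitz for the intrinsic metric, with $K\ge1$ universal. It preserves $\Delta$ and collapses $O\times\{\tau\}$ to $(q,\tau)$, where $q=\theta(e')$.

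### Step 6. The inverse sequence

Restore the indices. For $j\in J$, consider the tube
$$T_j=O_j\times[\tau_j,\tau_j+2r_j].$$
We have $B_j\subset T_j\subset5B_j$ by the speed bound, and $\Delta_j\subset2B_j$. By (5), the sets $T_j\cup\Delta_j$ are pairwise disjoint. By (F3), the bottom and top slices of $Y\cap T_j$ are $\theta(Y\cap\partial^-B_j)$ and $\theta(Y\cap\partial^+B_j)$.

Define $Y'$ from $Y\cap\{\rho\ge r_0\}$ by replacing, for each $j\in J$, the part in $O_j\times(\tau_j,\tau_j+2r_j]$ with
$$\theta(Y\cap\partial^+B_j)\times(\tau_j,\tau_j+2r_j].$$
The tubes have bounded diameter and meet both $Y$ and $Y'$. So $Y$ and $Y'$ are at finite Hausdorff distance.

Only finitely many $\tau_j$ lie below any bound. List their distinct values as $t_1<t_2<\cdots$, and put $t_0=r_0$. By (F3), membership in $Y'$ along a flow line can change only immediately after one of these levels. Thus
$$Y'\cap S_t=X_k\times\{t\}\qquad(t_{k-1}<t\le t_k)$$
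for certain sets $X_k\subset\partial B_0$, with $X_1=L_0\cong M$.

By (7), $X_{k+1}$ is obtained from $X_k$ as follows. For each $j$ with $\tau_j=t_k$, the disc $X_k\cap O_j$ is replaced by a punctured $L_j$ with the same boundary. So all $X_k$ are closed connected $n$-manifolds. In particular $Y'$ is unbounded, so $\mathcal S$ is infinite and the sequence $(t_k)$ is infinite.

The maps $\pi_j$ with $\tau_j=t_k$ have disjoint supports. In the coordinate $\theta$ they combine to a map $f_k:\partial B_0\to\partial B_0$. Since $X_k\cap\theta(\Delta_j)=\theta(Y\cap D_j)$ is a radial cone, $f_k$ maps $X_{k+1}$ onto $X_k$. This restriction satisfies the first two hypotheses of Lemma 1, with pinch points $q_j$ and labels $L_j$.

Suppose $M$ is oriented. Outside the open balls, $V$ is tangent to the open top cells of $Y$. It therefore orients transversals in these cells, invariantly under the flow. On $L_j$ this orientation is the boundary orientation over $\partial^+B_j$ and its opposite over $\partial^-B_j$. So each replacement exchanges the oriented disc $-(L_j\cap\partial^-B_j)$ for $L_j\cap\partial^+B_j$, which has the same oriented boundary. By induction, the transverse orientations orient every $X_k$, and each inserted piece carries the orientation of $L_j$.

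### Step 7. Identifying the limit

For $r_0\le t\le u$, define $\Phi_{t,u}:S_u\to S_t$ by flowing backwards and applying $f_k$ at each level $t_k\in[t,u)$. These maps satisfy $\Phi_{t,u}\Phi_{u,v}=\Phi_{t,v}$, and $\Phi_{t,u}$ sends $Y'\cap S_u$ onto $Y'\cap S_t$.

A backward trajectory moves at speed at most 2, apart from jumps of size at most 18 inside discs $\Delta_j$. By (5), distinct discs are at least $16s$ apart. So the trajectory visits at most $1+(u-t)/(8s)$ discs. For large $s$, this and (F1) give
$$\operatorname{dist}(x,\Phi_{t,u}x)\le3(u-t)+18,\tag{8}$$
$$\operatorname{Lip}(\Phi_{t,u})\le K^{1+(u-t)/(8s)}e^{-(u-t)/2}\le Ke^{-(u-t)/4}.\tag{9}$$
In (9) the spheres carry their intrinsic metrics. The bound holds near every point, and therefore globally.

A point of $\varprojlim X_k$ is the same as a *thread*: a family $y=(y_t)$ with $y_t\in Y'\cap S_t$ and $\Phi_{t,u}y_u=y_t$. Every point of $Y'$ lies on a thread, since the bonding maps are onto.

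By (8), $\angle_o(y_t,y_u)=O(e^{-t})$ for $t\le u\le t+1$. Summing, we see that $y_t$ converges to a point $\eta(y)\in\partial_\infty Y$, with
$$\angle_o(y_t,\eta(y))\le Ce^{-t}\tag{10}$$
for a constant $C$. Thus $\eta$ is continuous. By (10) its image is dense in $\partial_\infty Y'=\partial_\infty Y$, so by compactness it is onto.

If $\eta(y)=\eta(y')$, then (10) bounds the intrinsic distance between $y_u$ and $y_u'$ in $S_u$, independently of $u$. Letting $u\to\infty$ in (9) gives $y_t=y_t'$ for all $t$. Hence $\eta:\varprojlim X_k\to\partial_\infty Y$ is a homeomorphism.

It remains to check the density hypothesis of Lemma 1. Take $x\in X_k$ and a thread $y$ through $(x,t_k)$. For each large $u$, the point $y_u$ is within a bounded distance of some $a_j\in\mathcal S$. Then $|\tau_j-u|$ is bounded. By (8), the distance between $(q_j,\tau_j)$ and $y_{\tau_j}$ is bounded, and hence so is their intrinsic distance in $S_{\tau_j}$. By (9), the projections of these points $q_j$ to $X_k$ converge to $x$ as $u\to\infty$. They all have label $M$.

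Lemma 1 now gives $\partial_\infty Y\cong\mathcal X(M)$. ∎

## 6. Proof of Corollary B

A compact smooth submanifold of Euclidean space can be triangulated and PL embedded in the same space, so Theorem A applies to it.

**(1)** Take $W$ to be the compact region bounded by $M$.

**(3)** By Hirsch [Hi], $M$ embeds smoothly in $\mathbb R^5$. Being oriented and of codimension two, it bounds an oriented Seifert hypersurface $W\subset\mathbb R^5$.

**(4)** Every compact PL $(n+1)$-manifold embeds in $\mathbb R^{2n+3}$ by general position. This settles the oriented case. If $M$ is non-orientable, take $W=M^\circ\times[0,1]$, where $M^\circ$ is punctured $M$. Then $\partial W=M\#M$, and $\mathcal X(M\#M)\cong\mathcal X(M)$ by formula (1).

**(2)** For a prime $p\ge5$, let $\Sigma_p$ be the Brieskorn homology sphere $\Sigma(2,3,p)$. It is the $p$-fold cyclic cover of $\mathbb S^3$ branched over the trefoil. Its fundamental group $E_p$ is a perfect central extension of the $(2,3,p)$ triangle group [Mi].

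By Zeeman [Z], the punctured manifold $\Sigma_p^\circ$ is a fibre of the $p$-twist spun trefoil in $\mathbb S^4$. So $\Sigma_p^\circ\times[0,1]$ embeds in $\mathbb R^4$, and
$$W_p=\Sigma_p^\circ\times[0,1]^{n-2}$$
embeds in $\mathbb R^{n+1}$. Since $W_p$ is acyclic, $M_p=\partial W_p$ is a homology $n$-sphere. By van Kampen's theorem, $\pi_1M_p$ is $E_p*E_p$ for $n=3$ and $E_p$ for $n\ge4$.

Theorem A realizes $\mathcal X(M_p)$ in $\partial_\infty\mathbb H^{n+2}$. This space is an inverse limit of homology spheres $X_k$ under degree-one maps, with $X_1=M_p$, so it is a Čech cohomology $n$-sphere. For $n=3$ and $p=5$ it is $\mathcal X(\Sigma_5\#\overline{\Sigma_5})$, the example of [DLMR2].

We distinguish these spaces by their finite coverings. The triangle group is nontrivial and residually finite, so $X_1$ has a nontrivial connected finite covering. The bonding maps are surjective on fundamental groups, so this covering pulls back to a connected covering of each $X_k$, and hence of the limit. Thus $\mathcal X(M_p)$ is not a sphere.

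On the other hand, a finite quotient of the $(2,3,p)$ triangle group of order prime to $p$ is trivial. So a finite quotient of $E_p$ of order prime to $p$ is abelian and perfect, hence trivial. Therefore every action of $E_p$ on fewer than $p$ points is trivial. Each $\pi_1X_k$ is a free product of copies of $E_p$, and every finite covering of the inverse limit is pulled back from some $X_k$. So all coverings of $\mathcal X(M_p)$ of degree less than $p$ are trivial. Letting $p\to\infty$ gives infinitely many homeomorphism types.

**Optimality.** The bonding maps have degree one mod 2, so $\check H^n(\mathcal X(M);\mathbb Z/2)\ne0$. This group vanishes for proper closed subsets of $\mathbb S^n$. Hence $\mathcal X(M)$ embeds in $\partial_\infty\mathbb H^{n+1}$ only if it is a sphere. ∎

## 7. Proof of Theorem C

The group $\Gamma_q$ is generated by involutions $s_1,\dots,s_5$. The products $s_1s_2$, $s_2s_3$, $s_3s_4$, $s_4s_5$ have orders $q,3,3,q$, and all other pairs commute.

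**Convex cocompactness.** The Gram matrix is positive definite on the indices $\{1,2,4,5\}$. Its principal minor on $\{1,2,3\}$ is $\sin^2(\pi/q)-\frac14<0$. So it has signature $(4,1)$. By Vinberg [V, Theorem 2.1], it is the Gram matrix of a Coxeter polyhedron $P\subset\mathbb H^4$, whose reflection group is $\Gamma_q$.

Let $\xi$ be an ideal point of $P$. The walls through $\xi$ have normals in $\xi^\perp$, so their Gram matrix is positive semidefinite. Every connected subdiagram is either spherical or contains the indefinite diagram $[q,3]$. Hence the reflections in these walls generate a finite group.

The translates of the closure of $P$ under this finite group cover a neighbourhood of $\xi$ in the compactification, so $\xi$ is not a limit point. Thus $P$ meets the convex hull of the limit set in a compact set, and $\Gamma_q$ is convex cocompact.

**The limit set.** We use [Sw1, Theorem 3], which concerns groups introduced by Mosher and Sageev:

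> Remove open horoball neighbourhoods of the cusps from a noncompact finite-volume hyperbolic $(n+1)$-manifold with toral cusps. Suppose the boundary tori have no closed geodesic of length at most $2\pi$. Collapse each torus to a point. Then the fundamental group of the resulting space is hyperbolic, with boundary $\mathcal X(T^n)$.

The Coxeter group $\Gamma_\infty=[\infty,3,3,\infty]$ is the reflection group of the finite-volume pyramid
$$\{(x,y,t):0\le x,y\le\tfrac12,\ t>0,\ x^2+y^2+t^2\ge1\}$$
in the upper half-space model of $\mathbb H^3$. In order, its walls are $x=0$, $x=\frac12$, the unit hemisphere, $y=\frac12$ and $y=0$. Its only ideal vertex is $\infty$, with stabilizer $D_\infty\times D_\infty$. The kernel of $\Gamma_\infty\to\Gamma_q$ is normally generated by
$$A=\langle(s_1s_2)^q,(s_4s_5)^q\rangle,$$
the group of translations by $q\mathbb Z^2$.

Choose a torsion-free normal subgroup $G$ of finite index in $\Gamma_q$, consisting of elements of even length. Let $\widehat G$ be its preimage in $\Gamma_\infty$. Finite subgroups of $\Gamma_\infty$ are conjugate into finite standard subgroups, and these inject into $\Gamma_q$. So $\widehat G$ is torsion-free.

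The stabilizer of $\infty$ maps to a finite subgroup of $\Gamma_q$ with kernel $A$. Hence the cusp subgroups of $\widehat G$ are exactly the $\Gamma_\infty$-conjugates of $A$.

Distinct $\Gamma_\infty$-translates of the horoball $\{t>1\}$ are disjoint. Cut off the cusps of $\mathbb H^3/\widehat G$ along the translates of $\{t=1.1\}$. The boundary tori have systole $q/1.1>2\pi$. Collapsing them gives a space whose fundamental group is $\widehat G$ modulo all $\Gamma_\infty$-conjugates of $A$, which is $G$. The quoted theorem shows that the limit set of $\Gamma_q$ is $\partial G\cong\mathcal X(T^2)$.

**Two generators.** Let $q$ be odd, and put
$$g=s_1s_2s_4,\qquad h=s_2s_3s_5.$$
Then $g^q=s_4$ and $h^3=s_5$, so $\langle g,h\rangle$ contains $s_4$, $s_5$, $s_1s_2$ and $s_2s_3$. It also contains
$$(s_2s_3)^{-1}s_4(s_2s_3)=s_3s_4s_3=s_4s_3s_4.$$
Hence it contains $s_3$, then $s_2$, then $s_1$. So $\Gamma_q=\langle g,h\rangle$.

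**Minimality.** The Pontryagin sphere does not embed in $\mathbb S^2$, so the dimension cannot be lowered. A cyclic group has at most two limit points. Finally, consider a discrete group generated by at most four reflections of any $\mathbb H^d$. If the normals span a Lorentzian subspace, the group preserves a totally geodesic subspace of dimension at most 3. Otherwise it fixes a point of $\mathbb H^d\cup\partial_\infty\mathbb H^d$ and is elementary. In both cases its limit set embeds in $\mathbb S^2$. ∎
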